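\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\operatorname{id}}

\title{Quasiconformal extension of motions: a $\lambda$-lemma in space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{quasiconformal mapping, quasiconformal motion, cross-ratio, isotopy extension}
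\subjclass[2020]{30C65, 30C62}

\begin{document}

\begin{abstract}
Let an arbitrary subset of the $n$-sphere move so that the cross-ratio of any four of its points has bounded hyperbolic speed. We prove that the motion extends to quasiconformal mappings $F_t$ of the sphere with $K(F_t\circ F_s^{-1})\le(1+\eps)e^{C|t-s|}$, where $C$ depends only on $n$, $\eps$ and the speed. This gives an extension theorem of Sullivan--Thurston type in every dimension. For $n\ge3$ we show that the factor $1+\eps$ cannot be removed, and that bounded speed cannot be weakened to equicontinuity.
\end{abstract}

\maketitle

\section*{Introduction}

An isotopy of a subset of the sphere need not extend to the sphere. In the plane, holomorphic dependence on the parameter forces an extension to exist, however irregular the set is. This paper concerns the corresponding problem for a real parameter and for subsets of $\Sn=\R^n\cup\{\infty\}$, $n\ge2$.

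\begin{defn}
The \emph{cross-ratio} $\Cr(a,b,c,d)$ of four distinct points of $\Sn$ is the number $\zeta$ with $\operatorname{Im}\zeta\ge0$ such that
\[
|\zeta|=\frac{|a-b||c-d|}{|a-c||b-d|},\qquad
|1-\zeta|=\frac{|b-c||a-d|}{|a-c||b-d|}.
\]
It is M\"obius invariant, and for $d=\infty$ the triangle $(a,b,c)$ is similar to $(0,\zeta,1)$. It belongs to $\Omega=\C\smallsetminus\{0,1\}$, which carries the hyperbolic distance $d_\Omega$ of curvature $-1$.

A \emph{motion} of $E\subset\Sn$ is a family of injections $f_t:E\to\Sn$, $0\le t\le T$, such that $f_0=\id$ and each trajectory $t\mapsto f_t(x)$ is continuous. It has \emph{speed at most $1$} if all the paths
\[
t\longmapsto\Cr(f_t(a),f_t(b),f_t(c),f_t(d))\qquad(a,b,c,d\in E\text{ distinct})
\]
are $1$-Lipschitz for $d_\Omega$. It is a \emph{quasiconformal motion} if these paths are equicontinuous. Quasiconformal mappings are sense-preserving, and $K(F)$ denotes the maximal dilatation.
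\end{defn}

The model result is the extended $\lambda$-lemma.

\begin{thm}[Ma\~n\'e--Sad--Sullivan \cite{MSS}, Sullivan--Thurston \cite{ST}, Bers--Royden \cite{BR}, S\l odkowski \cite{Sl}]\label{thm:lambda}
Every holomorphic motion of a subset of $\widehat\C$ over the unit disk $\D$ extends to a holomorphic motion $F_\lambda$ of $\widehat\C$, and $K(F_\lambda)\le\frac{1+|\lambda|}{1-|\lambda|}$.
\end{thm}

Sullivan and Thurston introduced quasiconformal motions in the plane as a real counterpart of holomorphic motions. They asserted that such motions over an interval always extend to the sphere \cite[Theorem 3]{ST}. Jiang, Mitra, Shiga and Wang \cite{JMSW} found a counterexample, and proved the assertion for \emph{tame} motions, a class defined by means of quasiconformal mappings of the whole sphere (see also \cite{JMW}).

This leaves the problem of finding a condition on cross-ratios alone which forces an extension, and of deciding whether any such theorem holds for $n\ge3$, where the Beltrami equation is not available. We solve it as follows.

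\begin{thm}\label{thm:main}
For $n\ge2$ and $\eps>0$ there is $C=C(n,\eps)$ with the following property. Let $f_t$ be a motion of an arbitrary set $E\subset\Sn$ with speed at most $1$. Then there are quasiconformal mappings $F_t:\Sn\to\Sn$ such that $F_0=\id$, $F_t|_E=f_t$ and
\begin{equation}\label{eq:main}
K(F_t\circ F_s^{-1})\le(1+\eps)\,e^{C|t-s|}\qquad(0\le s,t\le T).
\end{equation}
If no $f_t(E)$ lies in a round $(n-2)$-sphere, then $F_t$ can be chosen to be an isotopy of $\Sn$, with $C$ depending also on the nondegeneracy constant $\tau$ of the motion defined in \S\ref{sec:main}.
\end{thm}

The Schwarz--Pick lemma and the change of parameter $t\mapsto\log\frac{1+t}{1-t}$ immediately give a statement in the style of Theorem \ref{thm:lambda}.

\begin{cor}
Let $f_t$, $0\le t\le T<1$, be a motion of $E\subset\Sn$. Suppose that each cross-ratio path agrees at every time, up to complex conjugation, with a holomorphic map $\D\to\Omega$. Then $f_t$ extends to a quasiconformal mapping of $\Sn$ with $K\le2\bigl(\frac{1+t}{1-t}\bigr)^{C(n)}$.
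\end{cor}

In space, neither the factor $1+\eps$ nor the bound on the speed can be dropped.

\begin{thm}\label{thm:sharp}
Let $n\ge3$.
\begin{enumerate}
\item[(a)] There is a motion of a countable compact set, with speed at most $1$, which has no extension $F_t$ such that $F_0=\id$ and $K(F_t\circ F_s^{-1})\to1$ uniformly as $|t-s|\to0$. In particular, it does not extend to a quasiconformal motion of $\Sn$ by homeomorphisms.
\item[(b)] There is a quasiconformal motion $f_t$ of a compact set such that no $f_t$ with $t>0$ extends to a quasiconformal mapping of $\Sn$.
\end{enumerate}
\end{thm}

To prove Theorem \ref{thm:main}, we record the location and length of each chord of $E$ as a point of hyperbolic $(n+1)$-space. The inner product of the directions of two chords then changes at a rate controlled by their hyperbolic distance (Lemma \ref{lem:chords}). It suffices to find a slowly varying field of rotations which follows all these directions (Lemma \ref{lem:glue}).

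The difficulty is that where $E$ is nearly flat, the directions neither determine a rotation nor bound its speed. Proposition \ref{prop:key} overcomes this by a descending induction on the dimension that the directions span. At each step the missing normal vectors are supplied by parallel transport in an auxiliary bundle of bounded curvature.

\begin{rem}
The closest results in space that we know concern a single map of small distortion. Tukia and V\"ais\"al\"a \cite{TV} and V\"ais\"al\"a \cite{V2} extend such maps from planes, spheres, thick sets and other special sets. Azzam, Badger and Toro \cite{ABT} extend maps which are assumed to be well approximated by a compatible family of affine maps. In Theorem \ref{thm:main} the set is arbitrary, and the main task is to produce such a family. We know of no earlier theorem of this kind for $n\ge3$.
\end{rem}

\section{Cross-ratio and the directions of chords}

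In this section $E\subset\R^n$, and $f_t$, $0\le t\le1$, is a motion of $E\cup\{\infty\}$ which fixes $\infty$ and has speed at most $1$.

The hyperbolic density of $\Omega$ is at least $1/\bigl(|\zeta|(5+|\log|\zeta||)\bigr)$, by \cite{H}. Hence every cross-ratio path satisfies
\begin{equation}\label{eq:logspeed}
\Bigl|\frac{d}{dt}\log\zeta\Bigr|\le5+\bigl|\log|\zeta|\bigr|\quad\text{a.e.}
\end{equation}
This is an infinitesimal form of Shishikura's estimate \cite[Lemma 5]{Sh}, which uses $d_\Omega$ to control modulus and argument together.

\begin{defn}
Let $\HH=\R^n\times(0,\infty)$, with hyperbolic distance $d$. A \emph{chord} is an ordered pair $i=(x,y)$ of distinct points of $E$. Put
\[
p_i=(x,|x-y|)\in\HH,\qquad
\ell_i(t)=|f_t(y)-f_t(x)|,\qquad
u_i(t)=\frac{f_t(y)-f_t(x)}{\ell_i(t)}.
\]
\end{defn}

\begin{lem}\label{lem:chords}
There is an absolute constant $C_1\ge1$ such that, for any chords $i,j$, the functions $\langle u_i,u_j\rangle$ and $\log(\ell_i/\ell_j)$ are Lipschitz on $[0,1]$ with constant $C_1(1+d(p_i,p_j))$.
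\end{lem}

\begin{proof}
Write $x,y$ and $z,w$ for the endpoints of the chords at time $t$. We may assume $\{x,y\}\ne\{z,w\}$. Let $\sigma$ be the sum of the six squared distances between these points, and put $\Delta=\log\frac{\sigma}{\ell_i\ell_j}\ge0$. At time $0$ we have
\[
2\cosh d(p_i,p_j)=\frac{|x-z|^2+\ell_i^2+\ell_j^2}{\ell_i\ell_j},
\]
so $\Delta(0)\le d(p_i,p_j)+\log36$. Ratios of nonzero distances are locally Lipschitz in $t$ by \eqref{eq:logspeed}. By Gronwall's inequality, it suffices to show that $\Delta$, $\log(\ell_i/\ell_j)$ and $g=\langle u_i,u_j\rangle$ have derivative $O(1+\Delta)$ almost everywhere.

At the time considered, reverse the chords if necessary so that $|x-z|$ is the largest distance between a point of $\{x,y\}$ and a point of $\{z,w\}$. Put
\[
e=\frac{z-x}{|z-x|},\quad a=\frac{\ell_i}{|z-x|},\quad b=\frac{\ell_j}{|z-x|},\quad m=\frac{|y-w|}{|z-x|},
\]
and $\alpha=\langle u_i,e\rangle$, $\beta=\langle u_j,e\rangle$. Then $\frac12e^{-\Delta}\le a,b\le2$ and $m\le1$. Apply \eqref{eq:logspeed} to $(x,y,z,\infty)$ and $(z,w,x,\infty)$. It shows that $\log a$, $\log b$, $\alpha$ and $\beta$ have derivative $O(1+\Delta)$. (If $y=z$ or $w=x$, the corresponding quantities are constant.) This settles $\log(\ell_i/\ell_j)$.

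If the chords share an endpoint, \eqref{eq:logspeed} applied to the angle there gives $\dot g=O(1+\Delta)$. Otherwise let $\zeta=\Cr(x,y,z,w)$. We have
\begin{gather*}
|\zeta|=\frac{ab}{m},\qquad
m^2|1-\zeta|^2=(1-2a\alpha+a^2)(1+2b\beta+b^2),\\
m^2=1+a^2+b^2-2a\alpha+2b\beta-2abg.
\end{gather*}
Substitution in $2\operatorname{Re}\zeta=1+|\zeta|^2-|1-\zeta|^2$ gives
\[
g=2\alpha\beta+b\alpha-a\beta-m\cos\arg\zeta.
\]
By \eqref{eq:logspeed}, both $\arg\zeta$ and $\log m=\log(ab)-\log|\zeta|$ have derivative $O(1+\Delta+|\log m|)$. Since $m|\log m|\le1$, we again get $\dot g=O(1+\Delta)$.

Finally, $\sigma/|z-x|^2\ge1$ is a polynomial in the bounded quantities $a,b,\alpha,\beta,g$. Hence $\dot\Delta=O(1+\Delta)$.
\end{proof}

\section{Gluing of similarities}

The next lemma is a Whitney-type construction of a known kind; compare \cite{TV}, \cite{V2}, \cite{ABT}. We give the proof because we need the explicit formula.

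\begin{lem}\label{lem:glue}
There are $\kappa_0>0$ and $C_2$, depending only on $n$, with the following property. Let $\emptyset\ne E\subset\R^n$, $f:E\to\R^n$ and $0<\kappa\le\kappa_0$. For each $p\in\HH$ let $A_p$ be a positive multiple of a rotation. Suppose that
\begin{align}
\|A_q-A_p\|&\le\bigl(e^{\kappa(1+d(p,q))}-1\bigr)\|A_p\|,\label{eq:g1}\\
|f(y)-f(x)-A_{(x,|x-y|)}(y-x)|&\le\kappa\|A_{(x,|x-y|)}\|\,|y-x|\label{eq:g2}
\end{align}
for all $p,q\in\HH$ and all distinct $x,y\in E$. Then $f$ extends to a quasiconformal mapping $F$ of $\R^n$ with $K(F)\le1+C_2\kappa$.
\end{lem}

\begin{proof}
Implied constants depend only on $n$, and we take $\kappa_0\le1/2$. If $|x'-x|=O(R)$ and $r=O(R)$, then $d((x',r),(x,R))\le\log(R/r)+O(1)$. So \eqref{eq:g1} gives
\begin{equation}\label{eq:g3}
r\|A_{(x',r)}-A_{(x,R)}\|=O(\kappa R\|A_{(x,R)}\|).
\end{equation}
By \eqref{eq:g1} and \eqref{eq:g2}, $f$ is H\"older continuous on bounded sets, so it extends continuously to $\overline E$.

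Take the Whitney cubes $Q$ of $\R^n\smallsetminus\overline E$ and the associated partition of unity $\omega_Q$, with $|\nabla\omega_Q|=O(1/\diam Q)$; see \cite[Chap.~VI]{St}. Choose $x_Q\in E$ with $\dist(x_Q,Q)\le2\dist(E,Q)$. Let $F=f$ on $\overline E$, and elsewhere let
\begin{equation}\label{eq:whitney}
F=\sum_Q\omega_QT_Q,\qquad T_Q(z)=f(x_Q)+A_{(x_Q,\diam Q)}(z-x_Q).
\end{equation}

Given $x\in\R^n$ and $r>0$, put $R=\max(r,\dist(x,E))$ and $A=A_{(x,R)}$. We claim that
\begin{equation}\label{eq:g4}
|F(y)-F(x)-A(y-x)|=O(\kappa r\|A\|)\qquad(|y-x|\le r).
\end{equation}
Let $x_0\in\overline E$ be nearest to $x$, and let $T(z)=f(x_0)+A(z-x_0)$. By \eqref{eq:g2} and \eqref{eq:g3}, we have $|f-T|=O(\kappa R\|A\|)$ at the points of $\overline E$ within distance $O(R)$ of $x$. By \eqref{eq:g3} again, the same bound holds for $|T_Q-T|$ on $B(x,R)\cap\operatorname{supp}\omega_Q$. Hence it holds for $|F-T|$ on the closed ball $B(x,R)$. This proves \eqref{eq:g4} if $r\ge R/2$.

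If $r<R/2$, the cubes that contribute on $B(x,r)$ have diameter comparable to $R$. On this ball,
\[
DF-A=\sum_Q\omega_Q(DT_Q-A)+\sum_Q(T_Q-T)\otimes\nabla\omega_Q=O(\kappa\|A\|),
\]
and \eqref{eq:g4} follows.

By \eqref{eq:g1}, $r\|A_{(x,r)}\|$ tends to $0$ as $r\to0$ and to $\infty$ as $r\to\infty$. Thus for small $\kappa_0$, \eqref{eq:g4} shows that $F$ is continuous, injective, proper and of degree one. It also shows that the linear dilatation of $F$ is $1+O(\kappa)$ at every point. The metric definition of quasiconformality \cite[\S34]{V1} gives $K(F)\le(1+O(\kappa))^{n-1}$.
\end{proof}

\section{Key Proposition and Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{defn}
A \emph{system} is a family of points $p_i\in\HH$ and uniformly continuous unit vectors $u_i:\R\to\R^n$ such that
\begin{equation}\label{eq:gram}
|\langle u_i(t),u_j(t)\rangle-\langle u_i(s),u_j(s)\rangle|\le(1+d(p_i,p_j))\,|t-s|.
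\end{equation}
No common modulus of continuity is assumed for the $u_i$.
\end{defn}

The proof of the next statement occupies \S\ref{sec:frames}.

\begin{prop}[Key Proposition]\label{prop:key}
For $0<\eta<1$ there is $\delta=\delta(n,\eta)>0$ such that every system admits maps $R_p:[0,\delta]\to SO(n)$, $p\in\HH$, with $R_p(0)=I$ and
\begin{align}
\|R_p(t)-R_q(t)\|&\le\eta&&\text{if }d(p,q)\le1,\label{eq:k1}\\
|R_p(t)^{-1}u_i(t)-R_p(s)^{-1}u_i(s)|&\le\eta&&\text{if }|t-s|\le\frac{\delta}{1+d(p,p_i)}.\label{eq:k2}
\end{align}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $E$ has at least three points, since otherwise M\"obius maps suffice. By lifting one trajectory to a path in $SO(n+1)$, we may also assume that $\infty\in E$ is fixed by the motion.

It is enough to find $\delta_1>0$ such that the motion, restricted to $[0,\delta_1]$, has an extension with $F_0=\id$ and $K(F_t)\le(1+\eps)^{1/3}$. Indeed, we can then restart at the times $j\delta_1$ with the sets $f_{j\delta_1}(E)$ and compose the extensions. The resulting $F_t\circ F_s^{-1}$ is a product of at most $3+|t-s|/\delta_1$ such maps and their inverses, which gives \eqref{eq:main}.

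Extend the motion by constants in time if necessary. By Lemma \ref{lem:chords}, the chords form a system after rescaling time by $C_1$. Fix a small $\eta$ and let $\delta_1=\min(\delta(n,\eta),\eta)/C_1$. For $0\le t\le\delta_1$, Proposition \ref{prop:key} gives rotations $R_p(t)$ with
\begin{equation}\label{eq:rot}
\|R_p(t)-R_q(t)\|\le\eta(1+d(p,q)),\qquad|u_i(t)-R_{p_i}(t)u_i(0)|\le\eta.
\end{equation}

Let $h_i(t)=\log(\ell_i(t)/\ell_i(0))$. Lemma \ref{lem:chords} gives $|h_i-h_j|\le\eta(1+d(p_i,p_j))$ on $[0,\delta_1]$. Following McShane's formula, put
\[
H_p(t)=\inf_i\bigl(h_i(t)+2\eta\,d(p,p_i)\bigr)-\inf_i2\eta\,d(p,p_i).
\]
Then $H_p(0)=0$, $|H_p-H_q|\le4\eta\,d(p,q)$ and $|H_{p_i}-h_i|\le\eta$. The first infimum may be restricted to chords with $p_i$ in a bounded set independent of $t$. By Lemma \ref{lem:chords}, $H_p$ is therefore continuous in $t$.

The matrices $A_p=e^{H_p(t)}R_p(t)$ and the map $f_t$ satisfy \eqref{eq:g1} and \eqref{eq:g2} with $\kappa=5\eta$. For small $\eta=\eta(n,\eps)$, Lemma \ref{lem:glue} gives the required $F_t$. Formula \eqref{eq:whitney} gives $F_0=\id$. This proves the first assertion.

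Suppose now that no $f_t(E)$ lies in an $(n-2)$-sphere. By compactness of $[0,T]$, there is $\tau>0$ such that at each time some $n-1$ of the vectors $u_i(t)$ span a parallelepiped of volume at least $\tau$. This is the nondegeneracy constant.

Two rotations which are $\eta$-close on such vectors are $O(\eta/\tau)$-close on their span. They are then equally close on its normal, since rotations preserve cross products. So \eqref{eq:k2} and the continuity of the $u_i$ give
\[
\limsup_{t\to s}\|R_p(t)-R_p(s)\|=O(\eta/\tau)
\]
for all $p$ and $s$. Take $\eta\ll\tau$. A partition of unity in $t$, followed by projection to $SO(n)$, replaces each $R_p$ by a continuous path which starts at $I$ and is $O(\eta/\tau)$-close to it. Then \eqref{eq:rot} holds with $O(\eta/\tau)$ in place of $\eta$, and we proceed as before with $\eta=\eta(n,\eps,\tau)$.

Use the same $\omega_Q$ and $x_Q$ for all $t\in[0,\delta_1]$. Then $F_t(z)$ is continuous in $t$ for $z$ in the dense set $E\cup(\R^n\smallsetminus\overline E)$. The maps $F_t$ are uniformly quasiconformal and keep three points apart, so they are equicontinuous. Hence they form an isotopy. The same $\tau$ serves at every restart.
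\end{proof}

\section{Construction of the rotations}\label{sec:frames}

We need partitions of unity on $\HH$ at all large scales. Their existence reflects the finite Nagata dimension of $\HH$ \cite{LS}, but an explicit formula is available. Let $\chi(s)=\cos(\pi s/2)$ for $|s|\le1$ and $\chi(s)=0$ otherwise, so that $\sum_{m\in\Z}\chi(s-m)^2=1$.

\begin{lem}\label{lem:partition}
There are $r_0\ge1$ and $C_3$, depending only on $n$, with the following property. For each $r\ge r_0$ there is a $(C_3/r)$-Lipschitz map $\psi^r=(\psi^r_\nu)_\nu$ from $\HH$ to the unit sphere of $\ell^2$, whose coordinates have locally finite supports of diameter at most $r$.
\end{lem}

\begin{proof}
Let $r_0=8+4\sqrt n$ and $R=\lfloor r/8\rfloor$. For $\nu=(j,m)\in\Z\times\Z^n$ put
\[
\psi^r_\nu(x,y)=R^{-1/2}\,\chi\Bigl(\frac{j-\log y}{R}-1\Bigr)\prod_{l=1}^n\chi(e^{-j}x_l-m_l).
\]
The squares sum to $1$, and each support has diameter at most $4R+2\sqrt n\le r$. Only $O(R)$ coordinates are nonzero at a point, so $\|y\,\partial_y\psi^r\|=O(1/R)$. With $s_j=j-\log y$, we also have
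\[
\|y\nabla_x\psi^r\|^2=O\Bigl(R^{-1}\sum_{s_j>0}(s_j/R)^2e^{-2s_j}\Bigr)=O(R^{-3}).\qedhere
\]
\end{proof}

\begin{defn}
Consider a finite system and a number $r_*\ge1$. A \emph{$k$-tuple based in} $B\subset\HH$ is a matrix $U(t)=(u_{i_1}(t),\dots,u_{i_k}(t))$ with all $p_{i_l}\in B$. Its \emph{volume} is $\det(U^*U)^{1/2}$.

A \emph{site} is a triple $a=(p_a,t_a,r_a)\in\HH\times\R\times[1,\infty)$. Let $v_k(a)$ be the largest volume, at time $t_a$, of a $k$-tuple based in the closed ball $B(p_a,r_a)$. It is $0$ if there is no such tuple. Thus $v_0=1$ and $v_{n+1}=0$. Put
\[
W_k(\theta)=\{a:\ v_k(a)\ge\theta\ \text{ or }\ r_a\ge r_*\}.
\]

An \emph{$(\eta,\delta)$-framing} of a set $W$ of sites is a family of continuous maps $R_a:\R\to SO(n)$, $a\in W$, such that for all intervals $J$,
\begin{align}
\osc_J(R_a^{-1}u_i)&\le\eta&&\text{if }t_a\in J,\ \ |J|\le\frac{\delta}{r_a+d(p_a,p_i)},\tag{A}\\
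\osc_J(R_a^{-1}R_b)&\le\eta&&\text{if }t_a,t_b\in J,\ \ |J|\le\frac{\delta}{r_a+r_b+d(p_a,p_b)}.\tag{B}
\end{align}
Here $\osc_J$ denotes the diameter of the image of $J$.
\end{defn}

\begin{lem}\label{lem:induction}
For $0\le k\le n+1$ and $\theta,\eta\in(0,1)$ there is $\delta=\delta(n,k,\theta,\eta)>0$ such that, for every finite system and all sufficiently large $r_*$, the set $W_k(\theta)$ has an $(\eta,\delta)$-framing.
\end{lem}

\begin{proof}
We use descending induction on $k$. For $k=n+1$ all the sites have $r_a\ge r_*$. The finitely many $u_i$ are uniformly continuous, so $R_a\equiv I$ and $\delta=1$ work for large $r_*$.

Let $k\le n$, and let $\beta\in(0,\theta/2)$ be small. \emph{All implied constants below depend only on $n$ and $\theta$.} We construct an $(O(\beta),\delta)$-framing, so that a choice of $\beta=\beta(n,\theta,\eta)$ finishes the proof.

By induction, $W_{k+1}(\beta/2)$ has a $(\beta,\delta')$-framing $(S_a)$. By \eqref{eq:gram}, there is $c=c(n,\beta)\in(0,1)$ such that the volume of a tuple of at most $n+1$ vectors, based in a ball of radius $r\ge1$, changes by at most $\beta/2$ in time $c/r$. Put
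\[
\gamma=\frac{\min(c,\delta')}{1000},\qquad
N=\max\Bigl(\frac1\beta,\,800r_0\Bigr),\qquad
\delta=\frac{\beta\gamma}{4N}.
\]

\smallskip
\emph{Step 1. The scale at which $k+1$ independent directions appear.}
For $z=(p,t)\in\HH\times\R$, let $\rho(z)$ be the infimum of those $r$ for which some $b\in W_{k+1}(\beta)$ satisfies
\[
d(p,p_b)\le r-r_b,\qquad|t-t_b|\le c\Bigl(\frac1{r_b}-\frac1r\Bigr).
\]
Then $1\le\rho\le r_*$. The triangle inequality gives
\begin{equation}\label{eq:rho}
|\rho(p,t)-\rho(q,t)|\le d(p,q),\qquad
\Bigl|\frac1{\rho(p,t)}-\frac1{\rho(p,s)}\Bigr|\le\frac{|t-s|}{c}.
\end{equation}
By the choice of $c$, the site $(p,t,2\rho(z))$ lies in $W_{k+1}(\beta/2)$. We write $S_z$ for its frame.

Let
\[
Z=\{z=(p,t):\ \rho(z)\ge N/2,\ \ v_k(p,t,\rho(z)/100)\ge\theta/2\}.
\]
For $z\in Z$ choose a tuple $U_z$ which realizes this value of $v_k$. Let $\Pi(z)$ be the orthogonal projection onto $U_z(t)^\perp$, the orthogonal complement of the span of its columns. By the definition of $\rho$, we have $v_{k+1}(p,t,\rho(z)/2)<\beta$. Hence
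\begin{equation}\label{eq:flat}
\Pi(z)u_i(t)=O(\beta)\quad\text{if }d(p,p_i)\le\rho(z)/2.
\end{equation}
Consequently, if a $k$-tuple $U$ is based in $B(p,\rho(z)/2)$ and has volume at least $\theta/4$ at time $t$, then the projection onto $U(t)^\perp$ is $\Pi(z)+O(\beta)$.

\smallskip
\emph{Step 2. A partition of unity on $Z$.}
For $\alpha=(l,h,\nu)$ with $l,h\in\Z$ and $2^l\ge200r_0$, put
\[
\phi_\alpha(p,t)=\chi(\log_2\rho(p,t)-l)\;\chi(2^lt/\gamma-h)\;\psi_\nu^{2^l/200}(p).
\]
For $z\in Z$, the vector $\phi(z)=(\phi_\alpha(z))_\alpha$ has norm $1$ in $\ell^2$. By \eqref{eq:rho} and Lemma \ref{lem:partition},
\begin{equation}\label{eq:phi}
\|\phi(p,t)-\phi(q,t)\|=O\Bigl(\frac{d(p,q)}{\rho(p,t)}\Bigr),\qquad
\|\partial_t\phi(p,t)\|=O\Bigl(\frac{\rho(p,t)}{\gamma}\Bigr).
\end{equation}
The first bound holds whenever both points lie in $Z$. The second holds almost everywhere on any segment $\{p\}\times J\subset Z$.

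Let $Z_\alpha=\{z\in Z:\phi_\alpha(z)\ne0\}$, and discard the empty ones. If $z=(p,t)$ and $z'=(p',t')$ lie in $Z_\alpha$, then
\begin{equation}\label{eq:support}
\frac14\le\frac{\rho(z')}{\rho(z)}\le4,\qquad
d(p,p')\le\frac{\rho(z)}{100},\qquad
t'\in I_z:=\Bigl[t-\frac{4\gamma}{\rho(z)},\,t+\frac{4\gamma}{\rho(z)}\Bigr].
\end{equation}
Choose $z_\alpha\in Z_\alpha$ and put $S_\alpha=S_{z_\alpha}$. Suppose that $z\in Z_\alpha\cap Z_{\alpha'}$ and $d(p,p_i)\le\rho(z)/100$. By \eqref{eq:support}, the choice of $\gamma$, and (A), (B) for $S$,
\begin{equation}\label{eq:old}
S_\alpha^{-1}S_{\alpha'},\quad S_z^{-1}S_\alpha,\quad S_\alpha^{-1}u_i,\quad S_z^{-1}u_i
\quad\text{have oscillation at most $\beta$ on }I_z.
\end{equation}

\smallskip
\emph{Step 3. A Lipschitz model of the normal bundle.}
For $z=(p,t)\in Z_\alpha\cap Z_{\alpha'}$ let
\[
B_{\alpha\alpha'}(z)=S_\alpha(t)^{-1}\Pi(z)S_{\alpha'}(t).
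\]
This matrix is independent of $z$ up to $O(\beta)$. Indeed, let $z'=(p',t')$ be another such point. By \eqref{eq:support}, the tuple $U_z$ is based in $B(p',\rho(z')/2)$ and has volume at least $\theta/4$ at time $t'$. So $\Pi(z')$ is within $O(\beta)$ of the projection onto $U_z(t')^\perp$. The assertion now follows from \eqref{eq:old}.

Let $C_{\alpha\alpha'}$ be the value of $B_{\alpha\alpha'}$ at one point, using the same point for $C_{\alpha'\alpha}$. Put $C_{\alpha\alpha'}=0$ if $Z_\alpha\cap Z_{\alpha'}=\emptyset$. Let $\mathcal H$ be the Hilbert sum of copies of $\R^n$ indexed by $\alpha$. Define an isometry $\Phi(z):\R^n\to\mathcal H$ and a self-adjoint operator $\widetilde P(z)$ on $\mathcal H$ by
\[
\Phi(z)v=\bigl(\phi_\alpha(z)S_\alpha(t)^{-1}v\bigr)_\alpha,\qquad
\widetilde P(z)=\bigl(\phi_\alpha(z)\phi_{\alpha'}(z)C_{\alpha\alpha'}\bigr)_{\alpha,\alpha'}.
\]
The operator $\Phi\Pi\Phi^*$ is an orthogonal projection of rank $n-k$, with blocks $\phi_\alpha\phi_{\alpha'}B_{\alpha\alpha'}$.

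By the Cauchy--Schwarz inequality, a block matrix $(x_\alpha y_{\alpha'}M_{\alpha\alpha'})$ has norm at most $\|x\|\,\|y\|\sup\|M_{\alpha\alpha'}\|$. Hence
\[
\widetilde P=\Phi\Pi\Phi^*+O(\beta),\qquad
\|\widetilde P(z)-\widetilde P(z')\|\le2\|\phi(z)-\phi(z')\|.
\]
For small $\beta$, the spectrum of $\widetilde P(z)$ lies within $1/4$ of $\{0,1\}$. Let $P(z)$ be the spectral projection for the part near $1$. The resolvent integral over $|\lambda-1|=1/2$ gives
\begin{equation}\label{eq:P}
P=\Phi\Pi\Phi^*+O(\beta),\qquad
\|P(z)-P(z')\|=O(\|\phi(z)-\phi(z')\|).
\end{equation}
In particular, $P(z)$ has rank $n-k$.

\smallskip
\emph{Step 4. The new frames.}
Let $a\in W_k(\theta)$ and $z_a=(p_a,t_a)$. If $\rho(z_a)\le Nr_a$, put $R_a=S_{z_a}$.

Otherwise call $a$ \emph{fine}. Then $r_a<r_*$, so some $k$-tuple $U_a$ based in $B(p_a,r_a)$ has volume at least $\theta$ at time $t_a$. On the interval
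\[
J_a=\{t:|t-t_a|\le c/(Nr_a)\}
\]
its volume is at least $\theta/2$, and $\rho(p_a,t)\ge Nr_a/2$ by \eqref{eq:rho}. Thus $\{p_a\}\times J_a\subset Z$. Write $P_a,\Phi_a,\Pi_a$ for the restrictions of $P,\Phi,\Pi$ to this segment. Only finitely many indices $\alpha$ occur along it.

Choose an isometry $X_a(t_a)$ of $\R^{n-k}$ onto the range of $P_a(t_a)$, and solve
\[
\dot X_a=\dot P_aX_a\quad\text{on }J_a.
\]
Since $P_a\dot P_aP_a=0$, the function $(I-P_a)X_a$ solves a homogeneous linear equation and so vanishes. It follows that $X_a^*X_a$ is constant. Hence $X_a(t)$ is an isometry onto the range of $P_a(t)$ for all $t\in J_a$. Put
\[
G_a=U_a(U_a^*U_a)^{-1/2},\qquad Y_a=\Phi_a^*X_a.
\]
From $X_a=P_aX_a$ and \eqref{eq:P} we obtain
\begin{equation}\label{eq:Y}
Y_a=\Pi_aY_a+O(\beta),\qquad X_a=\Phi_aY_a+O(\beta).
\end{equation}

By \eqref{eq:flat} and \eqref{eq:Y}, the $n\times n$ matrix $(G_a,Y_a)$ is within $O(\beta)$ of an orthogonal matrix. It is continuous in $t$. Let $R_a$ be the orthogonal factor in its polar decomposition, extended by constants outside $J_a$. If $\det R_a=-1$, we change the sign of the first column. This affects no oscillation, and we suppress it in the notation.

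We claim that for every $a\in W_k(\theta)$,
\begin{equation}\label{eq:compare}
\osc_J(S_{z_a}^{-1}R_a)=O(\beta)\quad\text{if }t_a\in J,\ \ |J|\le\beta\gamma/\rho(z_a).
\end{equation}
Only fine sites need an argument. In that case $J\subset J_a\cap I_{z_a}$, and $\rho(p_a,t)\le2\rho(z_a)$ on $J$. By \eqref{eq:phi} and \eqref{eq:P}, both $\phi(p_a,\cdot)$ and $X_a$ have oscillation $O(\beta)$ on $J$. Therefore
\[
S_{z_a}(t)^{-1}Y_a(t)=\sum_\alpha\phi_\alpha(z_a)\,S_{z_a}(t)^{-1}S_\alpha(t)\,X_a(t_a)_\alpha+O(\beta),
\]
where $X_a(t_a)_\alpha$ is the $\alpha$-th block. By \eqref{eq:old} and the Cauchy--Schwarz inequality, this has oscillation $O(\beta)$. By \eqref{eq:old}, so does $S_{z_a}^{-1}U_a$, and hence so does $S_{z_a}^{-1}G_a$. This proves \eqref{eq:compare}.

\smallskip
\emph{Step 5. Verification of} (A).
Put $D=r_a+d(p_a,p_i)$, and let $t_a\in J$, $|J|\le\delta/D$. If $\rho(z_a)\le ND$, then \eqref{eq:compare} and (A) for $S_{z_a}$ give $\osc_J(R_a^{-1}u_i)=O(\beta)$.

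If $\rho(z_a)>ND$, then $a$ is fine, $J\subset J_a$, and $\rho(p_a,t)\ge ND/2$ on $J$. By \eqref{eq:flat} and \eqref{eq:Y}, we have $Y_a^*u_i=O(\beta)$ on $J$. By \eqref{eq:gram}, the vector $G_a^*u_i=(U_a^*U_a)^{-1/2}U_a^*u_i$ has oscillation $O(\delta)$. Again $\osc_J(R_a^{-1}u_i)=O(\beta)$.

\smallskip
\emph{Step 6. Verification of} (B).
Put $D=r_a+r_b+d(p_a,p_b)$, and let $t_a,t_b\in J$, $|J|\le\delta/D$. If one of $\rho(z_a),\rho(z_b)$ is at most $ND$, then both are at most $4ND$ by \eqref{eq:rho}. Thus \eqref{eq:compare} applies to $a$ and $b$, and (B) applies to $S_{z_a}$ and $S_{z_b}$. Together they give $\osc_J(R_a^{-1}R_b)=O(\beta)$.

Otherwise both sites are fine, $J\subset J_a\cap J_b$, and $\rho(p_a,t),\rho(p_b,t)\ge ND/2$ on $J$. As in Step 5, the blocks $Y_a^*G_b$ and $G_a^*Y_b$ are $O(\beta)$, and $G_a^*G_b$ has oscillation $O(\delta)$.

It remains to treat $Y_a^*Y_b$. By \eqref{eq:phi}, $\|\Phi_a-\Phi_b\|=O(1/N)=O(\beta)$. So \eqref{eq:Y} gives
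\[
Y_a^*Y_b=X_a^*X_b+O(\beta).
\]
Using $P\dot PP=0$ once more, we find
\[
\frac{d}{dt}(X_a^*X_b)=X_a^*\dot P_a(P_b-P_a)X_b+X_a^*(P_a-P_b)\dot P_bX_b.
\]
By \eqref{eq:phi} and \eqref{eq:P}, each term has norm
\[
O\Bigl(\frac{\rho}{\gamma}\cdot\frac{D}{\rho}\Bigr)=O(D/\gamma),
\]
where $\rho=\rho(p_a,t)$ for the first term and $\rho=\rho(p_b,t)$ for the second. Hence $\osc_J(X_a^*X_b)=O(\delta/\gamma)=O(\beta)$. This proves (B) and completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Suppose first that the system is finite. The set $W_0(1/2)$ contains every site, and Lemma \ref{lem:induction} gives it an $(\eta/2,\delta_0)$-framing with $\delta_0=\delta_0(n,\eta)$. Put $\delta=\delta_0/3$ and
\[
R_p(t)=R_a(t)R_a(0)^{-1},\qquad a=(p,0,1).
\]
Then \eqref{eq:k1} follows from (B). For \eqref{eq:k2}, let $b=(p,s,1)$ and apply (B) and (A) to the two factors of $R_a^{-1}u_i=(R_a^{-1}R_b)(R_b^{-1}u_i)$.

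For a general system, the required conditions define closed subsets of the compact space $SO(n)^{\HH\times[0,\delta]}$. By the finite case, any finitely many of these subsets have a common point. Hence all of them do.
\end{proof}

\begin{rem}
Several devices in this section are classical. A bundle is embedded in a trivial one by a partition of unity, as in the construction of universal connections \cite{NR}. The correction of an almost idempotent by spectral projection is standard in $K$-theory, and the equation for $X_a$ is Kato's parallel transport \cite{K}. Induction on dimension also appears in the linear theory of Lipschitz selections \cite{Sv}.
\end{rem}

\appendix
\section*{Appendix A. Proof of Theorem \ref{thm:sharp}: two examples}

Write $\R^n=\R^{n-2}\times\C$ and $L=\R^{n-2}\times\{0\}$.

\subsection*{Example (a)}
Let $m_0=0$ and $m_j=2^j$ for $j\ge1$. Choose $\tau_j\in\{\frac1{10},\frac1{11},\dots\}$ so that $1/\tau_j\le10+j$ and each value occurs infinitely often. For $0\le t\le1$, the motion fixes the set
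\[
E_0=\{0,\infty\}\cup\{2^{-k}e_l:\ k\ge0,\ 1\le l\le n-2\}
\]
and moves the further points
\[
z_j(t)=2^{-m_j}\bigl(\tfrac34e_1,\ \tau_je^{im_jt/\tau_j}\bigr),\qquad j\ge0.
\]

\emph{The speed is bounded.} Permuting four points changes their cross-ratio by an isometry of $\Omega$. So we may consider $\zeta=\Cr(a,b,c,d)$ with $|a|\le|b|\le|c|\le|d|$. The distance between any two finite points of the set is comparable to the larger of their moduli. Hence $|\zeta|\asymp|b|/|c|$ and $|1-\zeta|\asymp1$.

Let $\Lambda$ be the length of the interval $I=[-\log_2|c|,-\log_2|b|]$. The hyperbolic density at $\zeta$ is $O\bigl(1/(|\zeta|(1+\Lambda))\bigr)$, so we must show that $|\dot\zeta/\zeta|=O(1+\Lambda)$.

Put $x^*=(x-a)/|x-a|^2$. Then $|\zeta|$ and $\arg\zeta$ are the ratio of the lengths of $c^*-d^*$ and $b^*-d^*$ and the angle between them. These lengths are comparable to $1/|c|$ and $1/|b|$. Therefore
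\[
|\dot\zeta/\zeta|=O\Bigl(\frac{|\dot a|+|\dot b|}{|b|}+\frac{|\dot c|}{|c|}+\frac{|c||\dot d|}{|d|^2}\Bigr),
\]
where the last term is omitted if $d=\infty$. We may compute in coordinates which rotate about $L$ with any angular velocity $\omega$. With $d_i=\dist(m_i,I)$, this gives
\begin{equation}\label{eq:ex}
|\dot\zeta/\zeta|=O\Bigl(\sum_i2^{-d_i}|m_i-\tau_i\omega|\Bigr),
\end{equation}
where the sum is over the points $z_i$ in the quadruple.

If the sum is empty there is nothing to prove. Otherwise let $j$ be an index in it with the least $d_j$. Every other index $i$ in it satisfies
\[
\max(m_i,m_j)\le2|m_i-m_j|\le2\Lambda+4d_i.
\]
If one of these has $d_i\le\Lambda$, then $m_j\le6\Lambda$, and $\omega=0$ makes \eqref{eq:ex} of order $1+\Lambda$. If none does, take $\omega=m_j/\tau_j$. The $j$-th term vanishes, and each other term is $O(2^{-d_i}(1+d_i)^2)=O(1)$. Thus the speed is bounded, and a rescaling of time makes it at most $1$.

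\emph{There is no extension.} Suppose that $F_t$ is an extension as in (a), and let $G=F_t\circ F_s^{-1}$. Each map $2^kG(2^{-k}x)$, $k\ge0$, fixes $0,\infty,e_1,\dots,e_{n-2}$. We use compactness of normalized quasiconformal mappings and Liouville's theorem. They show that for every $\gamma>0$ there is $h(\gamma)\in(0,1)$ with the following property: if $|t-s|\le h(\gamma)$ and $k\ge0$, then on the ball $|x|\le2^{2-k}$ the map $G$ is within $\gamma2^{-k}$ of a rotation about $L$. Since $G$ also fixes $z_0\notin L$, the same argument shows that $F_t$ is continuous in $t$.

Let $t_0=h(1/100)$ and $y_k=(0,2^{-k})$. For $t\le t_0$, let $\vartheta_k(t)$ be the continuous argument of the $\C$-coordinate of $F_t(y_k)$, with $\vartheta_k(0)=0$. The points $y_k$ and $y_{k+1}$ are turned through nearly the same angle modulo $2\pi$. By continuity $|\vartheta_{k+1}-\vartheta_k|\le1$, so
\[
\vartheta_k(t_0)\le\vartheta_0(t_0)+k.
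\]

Now let $\tau_j=\tau$. For $s,t\le t_0$ with $|t-s|\le h(\tau/100)$, the map $G$ turns $z_j(s)$ and $F_s(y_{m_j})$ through nearly the same angle. Hence $m_jt/\tau-\vartheta_{m_j}(t)$ changes by at most $1$ on any interval of this length. It follows that
\[
\frac{m_jt_0}{\tau}\le m_j+\vartheta_0(t_0)+\frac{t_0}{h(\tau/100)}+1.
\]
Letting $j\to\infty$ with $\tau_j=\tau$ gives $t_0\le\tau$. This is impossible, since $\tau$ can be arbitrarily small.

Finally, the hyperbolic metric of $\Omega$ dominates a multiple of the spherical metric. So for a quasiconformal motion of $\Sn$ by homeomorphisms fixing $\infty$, the linear dilatation of $F_t\circ F_s^{-1}$ tends uniformly to $1$ as $|t-s|\to0$. Such an extension is therefore excluded as well.

\subsection*{Example (b)}
We use a familiar twisting construction; compare the examples in \cite{V2}. Let
\[
E=(\R^{n-2}\times\{0,1\})\cup\{\infty\},\qquad f_t(x,w)=(x,e^{itx_1}w),\qquad f_t(\infty)=\infty.
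\]
This formula makes $f_t\circ f_s^{-1}$ a $(1+|t-s|)$-bi-Lipschitz map of the convex set $\{|w|\le1\}$. So $|\zeta|$ and $|1-\zeta|$ change by factors tending uniformly to $1$. This gives equicontinuity on compact parts of $\Omega$. It also does so near the punctures, because the hyperbolic length of a circle about a puncture tends to $0$ as the circle shrinks. Thus $f_t$ is a quasiconformal motion.

Suppose that $F$ is a quasiconformal extension of $f_t$ for some $t>0$. Consider the hyperbolic half-plane $\{(se_1,w):s\in\R,\ w>0\}$. Join $(0,1)$ to $(\ell e_1,1)$ in it, both by a straight segment and by a geodesic. The geodesic has length $O(\log\ell)$.

The two paths are homotopic in $\R^n\smallsetminus L$, so $\arg w$ changes by the same amount along their images. Along the image of the segment this amount is $t\ell$. Since $F$ is quasisymmetric and preserves $L$, there is $c>0$ such that $F$ maps each ball $B(z,c\dist(z,L))$ into $B(F(z),\frac12\dist(F(z),L))$. Along the image of the geodesic the change is therefore $O(\log\ell)$. This is a contradiction for large $\ell$. \hfill\qed

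\end{document}
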